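\documentclass[11pt,leqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Analytical proof of stability of isentropic viscous shock profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof by hand that the viscous shock profiles of isentropic gas dynamics are spectrally, hence nonlinearly, stable. Barker and Zumbrun proved this for seven profiles of a monatomic gas by Evans function computations in interval arithmetic. Our proof covers every amplitude and every adiabatic exponent $\gamma\ge 1$. It consists of differentiating one explicit Hermitian form along solutions of the eigenvalue ODE. The form is built from the effective velocity, which Vasseur and Yao used to treat zero-mass perturbations. It also shows that a suitably normalized Evans function $D$ satisfies $|D-1|<1$ on the whole closed right half-plane.
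\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{s:intro}

In this paper, we show that the stability theorem of Barker and Zumbrun \cite{BZ} follows from a two-line computation with the eigenvalue equations. The approach to shock stability begun in \cite{ZH} has two parts: a general theory, which deduces nonlinear from spectral stability, and a verification of spectral stability for the wave at hand. For large shocks the second part has mostly been left to the computer. We carry it out by hand for isentropic gas dynamics, and use the first part just as it is used in \cite{BZ}.

\medskip

The system in question, written in Lagrangian coordinates, is
\begin{equation}\label{eq:pde}
\begin{aligned}
v_t-u_x&=0,\\
u_t+P(v)_x&=(u_x/v)_x,
\end{aligned}
\end{equation}
with specific volume $v$, velocity $u$, and pressure $P(v)=a_0v^{-\gamma}$, where $a_0>0$ and $\gamma\ge1$. A viscous shock profile is a traveling wave $(\hat v,\hat u)(x-st)$ joining distinct states $(v_\pm,u_\pm)$ at $x=\pm\infty$.

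Matsumura and Nishihara \cite{MN} proved in 1985 that these waves are stable under zero-mass perturbations, subject to a restriction on the amplitude. Mascia and Zumbrun \cite{MZ1,MZ2} reduced stability under general perturbations, at any amplitude, to spectral conditions. Barker, Humpherys, Rudd and Zumbrun \cite{BHRZ} determined how far the estimate of \cite{MN} reaches and gave numerical evidence of stability beyond that range, and Humpherys, Lafitte and Zumbrun \cite{HLZ} treated the limit of infinite Mach number. In 2016, Barker and Zumbrun \cite{BZ} gave a computer-assisted proof for seven intermediate amplitudes with $\gamma=5/3$, and posed the full range of parameters as an open problem.

The work closest to ours belongs to a parallel line of research on zero-mass perturbations. Matsumura and Wang \cite{MW} removed the restriction on amplitude for a class of density-dependent viscosities, and noted that spectral stability follows in their case. Vasseur and Yao \cite{VY} removed it for power-law viscosities, including that of \eqref{eq:pde}, by rewriting the system in terms of the effective velocity $u-v_x/v$ of Shelukhin \cite{Sh} and Bresch and Desjardins \cite{BD}. He and Huang \cite{HH} extended this to general pressure and viscosity laws, and left open the case of nonzero mass \cite[Remark 1.1]{HH}.

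We take from \cite{VY,HH} the effective velocity and the weight $-1/P'(\hat v)$. With them we form a Hermitian expression $F$ in the unknowns of the eigenvalue ODE which is nondecreasing in $x$ whenever $\Re\lambda\ge0$. Along an eigenfunction, $F$ tends to zero at both ends of the line. It is therefore constant, and this forces the eigenfunction to vanish.

\subsection{Main result}\label{s:main}

After the scaling of Section \ref{s:background}, the profiles for a given $\gamma$ are indexed by $v_+\in(0,1)$, with $v_-=1$. Spectral stability is defined in Definition \ref{d:stable}. As in \cite{BZ}, a profile is \emph{nonlinearly $L^1\cap H^3\to L^p\cap H^3$ asymptotically orbitally stable} if solutions that start close enough in $L^1\cap H^3$ to the family of its translates stay close to the family in that norm, and approach it in $L^p\cap H^3$ as $t\to\infty$. Linear stability is the corresponding notion for the linearized equations, with the span of $(\hat v',\hat u')$ in place of the family of translates.

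\begin{theorem}\label{main}
For every $\gamma\ge1$ and every $v_+\in(0,1)$, the viscous shock profile of \eqref{eq:pde} is spectrally stable. Consequently it is linearly and nonlinearly $L^1\cap H^3\to L^p\cap H^3$ asymptotically orbitally stable for all $p>1$.
\end{theorem}

The main theorem of \cite{BZ} is the case $\gamma=5/3$, $v_+\in\{10^{-4},10^{-3},10^{-2},0.1,0.2,0.3,0.4\}$.

\subsection{Discussion and open problems}

The proof in \cite{BZ} needs a bound on unstable eigenvalues, the Evans function, validated enclosures of the profile and of the decaying solutions, and over thirty hours of interval arithmetic. None of these enters here. Our proof of spectral stability cites nothing, and the only property of the profile that it uses is monotonicity.

The cancellation that makes $F$ monotone is that of Vasseur and Yao, and we claim no credit for it. Identity \eqref{eq:identity} is the counterpart, for the eigenvalue ODE, of the lowest-order energy identity in their method; see \cite[Lemma 4.2]{HH}. The theorems of \cite{VY,HH} concern zero-mass data and do not address the spectrum, and we have not found their estimate applied to the problem of \cite{BZ}. Our contribution is to isolate it as a pointwise inequality for an ODE and to draw Theorem \ref{main} from it. This dispenses with the transformation of the nonlinear system and with the higher-order estimates and continuation argument of those papers. Indeed, no integral is estimated at all. The pointwise form also gives more than an integrated estimate would: it passes to the limit $\lambda\to0$, where the solutions defining the Evans function need no longer decay (Proposition \ref{p:evans}). Indefinite Lyapunov forms are a classical tool for separating stable from unstable solutions of linear ODE; see \cite{Co}.

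It would be interesting to find such a form for nonconvex pressure laws, or for nonisentropic gas dynamics. For the latter, Humpherys \cite{Hu} has recently proved spectral stability of sufficiently strong shocks, in a range of gas parameters, by a more elaborate energy estimate.

\section{Background}\label{s:background}

By the symmetry $(x,u)\to(-x,-u)$ we may suppose that $s<0$. Following \cite{BHRZ,BZ}, we take as new variables
\[
(x,t,v,u)\ \to\ \Big(-sv_-(x-st),\ s^2v_-t,\ \frac{v}{v_-},\ -\frac{u-u_-}{sv_-}\Big).
\]
The profile is then a stationary solution, with $(v_-,u_-)=(1,0)$, of
\begin{equation}\label{eq:scaled}
\begin{aligned}
v_t+v_x-u_x&=0,\\
u_t+u_x+(av^{-\gamma})_x&=(u_x/v)_x,
\end{aligned}
\end{equation}
where $a=a_0v_-^{-\gamma-1}s^{-2}$ in terms of the old variables. One integration gives $\hat u=\hat v-1$ and
\begin{equation}\label{eq:profile}
\hat v'=\hat v\,\phi(\hat v),\qquad \phi(v):=v-1+a(v^{-\gamma}-1).
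\end{equation}
The Rankine--Hugoniot condition $\phi(v_+)=0$ fixes $a=v_+^\gamma(1-v_+)/(1-v_+^\gamma)$. Since $\phi$ is strictly convex, it is negative between its zeros $v_+$ and $1$. So a profile exists exactly when $v_+<1$; it is unique up to translation, and satisfies $\hat v'<0$. Moreover
\begin{equation}\label{eq:lax}
\phi'(v_+)<0<\phi'(1).
\end{equation}

We set
\[
b(x):=\frac1{\hat v(x)},\qquad c(x):=a\gamma\,\hat v(x)^{-\gamma-1}.
\]
These functions are smooth and bounded, with bounded derivatives, and
\begin{equation}\label{eq:signs}
b>0,\qquad \inf c>0,\qquad c'>0.
\end{equation}

\subsection{The eigenvalue equations}

We linearize \eqref{eq:scaled} about the profile. Because $\hat u'=\hat v'$, the linearization of $u_x/v$ is $b\tilde u_x+b'\tilde v$. The eigenvalue problem for the linearized operator $L$, acting in $L^2\times L^2$ with domain $H^1\times H^2$, is thus
\begin{equation}\label{eq:eig}
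\begin{aligned}
\lambda\tilde v&=(\tilde u-\tilde v)',\\
\lambda\tilde u&=\big(b\tilde u'+(c+b')\tilde v-\tilde u\big)'.
\end{aligned}
\end{equation}
The integrated problem, for antiderivatives $(v,u)$ of $(\tilde v,\tilde u)$, is
\begin{equation}\label{eq:int}
\begin{aligned}
\lambda v+v'&=u',\\
\lambda u+u'&=(c+b')v'+bu''.
\end{aligned}
\end{equation}
This is the integrated system of \cite[Section 2.1]{BZ}. The coefficient written there as $h(\hat v)/\hat v^{\gamma+1}$ is our $c+b'$, since \eqref{eq:profile} gives
\[
\hat v^{\gamma+1}(c+b')=a\gamma-\hat v^{\gamma}\phi(\hat v)
=-\hat v^{\gamma+1}+a(\gamma-1)+(a+1)\hat v^\gamma=h(\hat v).
\]
System \eqref{eq:int} is equivalent to a first-order linear ODE for $(u,v,v')$ with smooth coefficients, so its solutions are smooth.

\begin{definition}\label{d:stable}
A number $\lambda$ is an \emph{eigenvalue} of \eqref{eq:int} if there is a nontrivial solution with $(u,v,v')\to0$ as $x\to\pm\infty$. The profile is \emph{spectrally stable} if no eigenvalue of \eqref{eq:int} lies in $\{\Re\lambda\ge0\}$.
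\end{definition}

Eigenfunctions in $H^1\times H^2$ are included, since for them $u$, $v$ and $v'=u'-\lambda v$ all belong to $H^1$.

\subsection{From spectral to nonlinear stability}

The inviscid part of \eqref{eq:scaled} has characteristic speeds $1\pm\sqrt c$, with eigenvectors $(1,\mp\sqrt c)^T$. Write $c_\pm=c(\pm\infty)$. As $\phi'(\hat v)=1-c$, the inequalities \eqref{eq:lax} say that $c_-<1<c_+$. So the shock is of Lax type. Its only outgoing characteristic is $1+\sqrt{c_+}$ at $x=+\infty$, with eigenvector $r=(1,-\sqrt{c_+})^T$.

The theory of Mascia and Zumbrun applies to a general class of hyperbolic--parabolic systems, of which \eqref{eq:pde} is a basic example. For \eqref{eq:pde} it reads as follows.

\begin{proposition}[\cite{MZ1,MZ2,Z}]\label{p:MZ}
Suppose that a Lax-type profile of \eqref{eq:scaled} satisfies the following conditions.
\begin{enumerate}
\item[(D1)] $L$ has no eigenvalue $\lambda\ne0$ with $\Re\lambda\ge0$.
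\item[(D2)] The profile is a transversal connection of the traveling-wave ODE.
\item[(D3)] The outgoing eigenvector $r$ and the jump $(v_+-v_-,u_+-u_-)^T$ are linearly independent.
\end{enumerate}
Then it is linearly and nonlinearly $L^1\cap H^3\to L^p\cap H^3$ asymptotically orbitally stable for all $p>1$.
\end{proposition}

We quote the conclusion in the form in which it is invoked in \cite[Section 1.1]{BZ}; the nonlinear decay rates in \cite{MZ2} are stated for $2\le p\le\infty$. This is the only outside result used in the proof of Theorem \ref{main}, and it is needed only for the second sentence of the theorem.

\section{Analytical Proof}

\subsection{A monotone form}

Given a solution of \eqref{eq:int}, define
\begin{equation}\label{eq:F}
w:=u-bv',\qquad F:=|u|^2-|u-v|^2-\frac{|w|^2}{c}.
\end{equation}
Here $w$ is the integrated perturbation of the effective velocity.

\begin{lemma}\label{l:identity}
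For every $\lambda\in\C$ and every solution of \eqref{eq:int},
\begin{equation}\label{eq:identity}
\frac12F'=\Re\lambda\,\Big(|v|^2+\frac{|w|^2}{c}\Big)+b|v'|^2+\frac{c'}{2c^2}|w|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The first equation of \eqref{eq:int} gives $u''=\lambda v'+v''$, so that $b'v'+bu''=\lambda bv'+(bv')'$. The two equations can therefore be written as
\[
(u-v)'=\lambda v,\qquad w'=cv'-\lambda w.
\]
It follows that
\begin{align*}
\tfrac12\big(|u|^2-|u-v|^2\big)'
&=\Re\big(\bar u(\lambda v+v')-(\bar u-\bar v)\lambda v\big)
=\Re(\bar uv')+\Re\lambda\,|v|^2,\\
\tfrac12\Big(\frac{|w|^2}{c}\Big)'
&=\Re(\bar wv')-\Re\lambda\,\frac{|w|^2}{c}-\frac{c'}{2c^2}|w|^2 .
\end{align*}
Subtract the second line from the first, and use $u-w=bv'$.
\end{proof}

\subsection{Stability of the profile}

\begin{lemma}\label{l:spectral}
System \eqref{eq:int} has no eigenvalue with $\Re\lambda\ge0$.
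\end{lemma}

\begin{proof}
Let $\Re\lambda\ge0$, and let $(u,v,v')\to0$ as $x\to\pm\infty$. Then $F(\pm\infty)=0$, while $F'\ge2b|v'|^2\ge 0$ by \eqref{eq:signs} and \eqref{eq:identity}. Hence $F\equiv0$ and $v'\equiv0$. Since $v$ decays, $v\equiv0$. Then $u'=\lambda v+v'\equiv0$, and so $u\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{l:spectral} is spectral stability. For the rest, we check the hypotheses of Proposition \ref{p:MZ}.

(D1) Let $(\tilde v,\tilde u)\in H^1\times H^2$ solve \eqref{eq:eig}, with $\Re\lambda\ge0$ and $\lambda\neq0$. Put
\[
v:=\lambda^{-1}(\tilde u-\tilde v),\qquad
u:=\lambda^{-1}\big(b\tilde u'+(c+b')\tilde v-\tilde u\big).
\]
By \eqref{eq:eig}, $v'=\tilde v$ and $u'=\tilde u$, so these two definitions are exactly the equations \eqref{eq:int}. The functions $u,v,v'$ lie in $H^1$ and thus vanish at $\pm\infty$. Lemma \ref{l:spectral} gives $u=v=0$, whence $\tilde u=\tilde v=0$.

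(D2) The traveling-wave ODE \eqref{eq:profile} is scalar. By \eqref{eq:lax}, the unstable manifold of $1$ and the stable manifold of $v_+$ are open intervals, so they meet transversally.

(D3) The jump is $(v_+-1)(1,1)^T$, which is not parallel to $r=(1,-\sqrt{c_+})^T$.
\end{proof}

The proof of Theorem \ref{main} is now complete. The next two subsections record further consequences of Lemma \ref{l:identity}.

\subsection{Stability for other constitutive laws}

Replace the viscous term in \eqref{eq:pde} by $(\mu(v)u_x/v)_x$ with smooth $\mu>0$, and let $P$ be any smooth pressure with $P'<0\le P''$. Consider a profile with $\hat v'<0$, scaled so that $s=-1$. We still have $\hat u'=\hat v'$, so the integrated eigenvalue equations are again \eqref{eq:int}, now with $b=\mu(\hat v)/\hat v$ and $c=-P'(\hat v)$. These satisfy \eqref{eq:signs} with $c'\ge0$ in place of $c'>0$, which is all that Lemma \ref{l:spectral} requires. Every such profile is therefore spectrally stable.

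\subsection{The range of the Evans function}

We return to \eqref{eq:pde}. The main computation of \cite{BZ} shows that an Evans function has positive real part along a certain contour. For a suitable normalization, this holds on the whole closed right half-plane.

We recall the construction from \cite{MZ1,BHRZ}. For $\Re\lambda\ge0$, $\lambda\ne0$, the solutions of \eqref{eq:int} decaying at $-\infty$ form a space $S_-(\lambda)$ of dimension one, and those decaying at $+\infty$ form a space $S_+(\lambda)$ of dimension two. Both spaces are analytic in $\lambda$ and extend analytically to $\lambda=0$. An Evans function $D(\lambda)$ is the determinant, at $x=0$, of analytic bases of $S_-$ and $S_+$. Changing the bases or the coordinates multiplies $D$ by a nonvanishing analytic factor.

\begin{proposition}\label{p:evans}
The Evans function can be normalized so that $|D(\lambda)-1|<1$ for all $\Re\lambda\ge0$.
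\end{proposition}

\begin{proof}
For $\lambda\neq0$, monotonicity gives $F\ge0$ on $\R$ for solutions in $S_-$, and $F\le0$ on $\R$ for solutions in $S_+$. By continuity at each fixed $x$, the same is true for $\lambda=0$. If such a solution has $F(0)=0$, then $F$ vanishes on a half-line. On that half-line \eqref{eq:identity} gives $v'=w=0$, so $u=0$, and then $F=-|v|^2$ gives $v=0$. The solution is thus trivial. Hence $F(0)>0$ on $S_-\setminus\{0\}$ and $F(0)<0$ on $S_+\setminus\{0\}$.

Take $(y_0,y_1,y_2)=(u,\,u-v,\,w/\sqrt c)|_{x=0}$ as coordinates on the space of solutions, so that $F(0)=|y_0|^2-|y_1|^2-|y_2|^2$. Then $S_-$ is spanned by a vector $(1,\xi_1,\xi_2)$ with $|\xi|<1$. The plane $S_+$ does not contain $(1,0,0)$, so it is a graph $y_0=\eta_1y_1+\eta_2y_2$, and $|\eta|<1$. Both $\xi$ and $\eta$ are analytic in $\lambda$. In these bases,
\[
D=\det\begin{pmatrix}1&\eta_1&\eta_2\\ \xi_1&1&0\\ \xi_2&0&1\end{pmatrix}
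=1-\xi_1\eta_1-\xi_2\eta_2,
\]
and therefore $|D-1|\le|\xi||\eta|<1$.
\end{proof}

\end{document}
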